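\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tP}{\widetilde P}
\newcommand{\tE}{\widetilde E}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\begin{document}

\title{The Size of a Quenched Charged Polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The charged polymer of Kantor and Kardar is a simple random walk on $\Z^d$ whose $n$ steps carry independent symmetric charges $\pm1$, penalized by the sum of the squared charges accumulated at the sites. Its partition function is the characteristic function of a random walk in random scenery with frozen signs. We determine the size of the chain for almost every sequence of charges, in every dimension and at every temperature. For $d\ge2$ the chain collapses: all but $o(n)$ monomers fill a ball of radius $(\rho+o(1))(n/\log n)^{1/(d+2)}$, and we identify $\rho$, the density profile and the exact asymptotics of the logarithm of the partition function. For $d=1$ the span is $\Omega_n+n^{1/3}$ up to logarithmic factors, where $\Omega_n$ is the excess charge. Its exponent is thus $1/2$ at typical lengths, while almost every sample realizes all exponents in $[1/3,1/2]$ along subsequences.
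\end{abstract}

\section{Introduction}

Let $(S_i)_{i\ge0}$ be a simple random walk on $\Z^d$, viewed as a chain of monomers, and give the $i$-th monomer a random charge $\omega_i=\pm1$. Two monomers at the same site repel each other if their charges agree and attract each other otherwise. Up to an affine change, the energy of the first $n$ monomers is
\begin{equation}
H_n:=\sum_{x\in\Z^d}Q_n(x)^2,\qquad Q_n(x):=\sum_{i=1}^n\omega_i\ind{\{S_i=x\}}.
\end{equation}
The \emph{charged polymer}, introduced by Kantor and Kardar \cite{KK91}, is the law of the walk tilted by $e^{-\beta H_n}$. It is \emph{quenched} when the charges are frozen, as they are in a given molecule, and \emph{annealed} when they are averaged together with the walk.

The model is a close relative of the random walk in random scenery (RWRS). If $\xi$ is a scenery of independent standard Gaussian variables, then $e^{-\beta H_n}$ is the average over $\xi$ of $\exp(\mathrm{i}\sqrt{2\beta}\sum_{k\le n}\omega_k\xi(S_k))$. For RWRS, the effect of freezing the disorder is understood at the level of limit laws. Guillotin-Plantard, Poisat and dos Santos \cite{GPS} proved that the annealed functional central limit theorem in the plane holds for almost every scenery. The same is true for $d\ge3$ \cite{GP}, whereas on the line the quenched law has many limit points \cite{GHS}. We shall find this dichotomy again for the Gibbs measure, which lives on events far too rare to be seen by a limit law.

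Most rigorous work on charged polymers concerns the unweighted walk or the annealed measure. Limit laws for the energy were obtained in \cite{Ch,CK}, and in \cite{GS} with frozen charges; its lower tails were studied in \cite{As}. With neutral charges the annealed chain is self-attractive and contracts to the scale $(n/\log n)^{1/(d+2)}$; see \cite[Chapter 8]{dH}, which builds on \cite{BK}. The annealed phase diagram with biased charges is the subject of \cite{CHPP,BHP}.

Much less is known about the quenched measure. There are results when the sign of the interaction is reversed \cite{HKW}, and for a directed version of the model \cite{DGH,Po}. For the original model, the numerical work in \cite{KK91} suggested that the one-dimensional chain swells, with a size exponent larger than $1/2$. Caravenna, den Hollander, P\'etr\'elis and Poisat \cite{CHPP} asked whether it is subdiffusive, like the annealed chain, and whether its scaling depends on the sample. To our knowledge, the size of the quenched neutral chain had not been determined in any dimension. We answer the one-dimensional question up to logarithmic factors, and prove a shape theorem with exact constants for all $d\ge2$.

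\section{Notation, assumptions and results}

The letters $c,C$ stand for positive constants that depend only on $d$ and $\beta$, unless a subscript indicates otherwise. Inequalities involving $n$ are meant for large $n$. A site is even or odd according to the sum of its coordinates. The assumptions are as follows.

\paragraph{(A1)} $S$ is a simple random walk on $\Z^d$ started at $0$, with law $P$ and transition operator $\Pi$.

\paragraph{(A2)} The charges $\omega=(\omega_i)_{i\ge1}$ are independent and uniform on $\{-1,1\}$, with law $\PP$, and are independent of $S$.

\medskip
Fix $\beta\in(0,\infty)$. The quenched partition function and polymer measure are given by
\begin{equation}
Z_n^\omega(A):=E\big[e^{-\beta H_n}\ind{A}\big],\qquad Z_n^\omega:=E\big[e^{-\beta H_n}\big],\qquad P_n^\omega(A):=Z_n^\omega(A)/Z_n^\omega .
\end{equation}
Let $N_n(x):=\sum_{i=1}^n\ind{\{S_i=x\}}$ be the local times and $R_n:=\{S_1,\dots,S_n\}$ the range. Even and odd monomers never meet, so the appropriate notion of excess charge is
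\begin{equation}
\Omega_n:=\Big|\sum_{i\le n,\ i\text{ even}}\omega_i\Big|+\Big|\sum_{i\le n,\ i\text{ odd}}\omega_i\Big| .
\end{equation}

\begin{theo}\label{th:size}
Let $d\ge1$ and $\Gamma_n:=\Omega_n+n^{d/(d+2)}$. Under (A1) and (A2) there is a $C$ such that, for $\PP$-a.e.\ $\omega$ and all large $n$,
\begin{equation}
\Gamma_n(\log n)^{-C}\le-\log Z_n^\omega\le\Gamma_n(\log n)^{C},
\end{equation}
and
\begin{equation}
\lim_{n\to\infty}P_n^\omega\Big(\Gamma_n(\log n)^{-C}\le|R_n|\le\Gamma_n(\log n)^{C}\Big)=1 .
\end{equation}
\end{theo}

Let $\BB$ be the unit ball of $\R^d$, let $\lambda$ be the principal Dirichlet eigenvalue of $-\frac1{2d}\Delta$ in $\BB$, and let $\varphi\ge0$ be the eigenfunction with $\int\varphi^2=1$, extended by zero. Set
\begin{equation}
\alpha_n:=\Big(\frac n{\log n}\Big)^{\frac1{d+2}},\qquad e_n:=\frac n{\alpha_n^2}=\alpha_n^d\log n,\qquad
\chi:=\min_{a>0}\Big\{\frac\lambda{a^2}+\frac{|\BB|a^d}{d+2}\Big\}.
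\end{equation}
The minimum is attained at $\rho:=\big(2(d+2)\lambda/(d|\BB|)\big)^{1/(d+2)}$. Put $\varphi_\rho:=\rho^{-d/2}\varphi(\cdot/\rho)$.

\begin{theo}\label{th:shape}
Let $d\ge2$. Under (A1) and (A2), for $\PP$-a.e.\ $\omega$,
\begin{equation}\label{eq:free}
\lim_{n\to\infty}e_n^{-1}\log Z_n^\omega=-\chi .
\end{equation}
Moreover, there are centres $z_n=z_n(S)\in\R^d$ such that, for $\PP$-a.e.\ $\omega$, the measure $\frac1n\sum_{i=1}^n\delta_{S_i/\alpha_n-z_n}$ converges weakly, in $P_n^\omega$-probability, to $\varphi_\rho(z)^2dz$.
\end{theo}

\noindent\textbf{Remarks:}
(1) The two sums in $\Omega_n$ form a recurrent planar random walk. For $d=1$ the exponent $\log\Gamma_n/\log n$ therefore tends to $1/2$ in $\PP$-probability, and its set of limit points is almost surely $[1/3,1/2]$. In particular, neither the end-to-end distance nor the radius of gyration can have an exponent larger than $1/2$.

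(2) Since $\chi$ does not depend on $\beta$, comparing \eqref{eq:free} at $\beta$ and at $\beta/2$ shows that $H_n/e_n\to0$ in $P_n^\omega$-probability. Also $H_n\ge\Omega_n^2/|R_n|$. For $d=2$ it follows that $|R_n|/\alpha_n^2\to\infty$ in probability under $\PP(d\omega)P_n^\omega$. Thus almost all monomers lie in the disc, while almost all visited sites lie outside it.

(3) We do not determine the logarithmic factors for $d=1$, and Theorem~\ref{th:shape} does not locate individual monomers such as the endpoint.

\section{Outline of the proof}

The upper bounds on $Z_n^\omega$ are obtained by averaging over the charges, in the spirit of Donsker and Varadhan \cite{DV}, Bolthausen \cite{Bo} and Biskup and K\"onig \cite{BK}. The difficulty is the lower bound: with $\omega$ frozen, the walk must neutralize polynomially many sites at once.

For this we use \emph{hairpins}, that is, steps which are immediately retraced. Turning a hairpin moves one charge and leaves the rest of the path in place. The van der Waerden inequality for permanents shows that any charge profile that can be reached in this way on average is reached, up to bounded errors, with the probability predicted by a local limit theorem. There is an additional cost, the energy of a flow carrying the charges to their targets. It is negligible for $d\ge3$. For $d\le2$ we first reduce it by vector balancing.

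For $d\le2$ the excess charge must also be removed. We split it along a tree of nested intervals, so that it ends up in many short pieces, and fold the neutral remainders into beads. Necklaces of beads were proposed heuristically by Kantor and Kardar \cite{KK94} for Coulomb interactions.

Besides standard facts on random walks and sums of independent variables, we use four results.
\begin{itemize}
\item[(F1)] A doubly stochastic $k\times k$ matrix has permanent at least $k!/k^k$ \cite{Eg,Fa}.
\item[(F2)] If $G:\R^m\to\R$ is convex and $1$-Lipschitz, then $G(\omega_1,\dots,\omega_m)$ exceeds its median by more than $t$ with probability at most $4e^{-t^2/16}$ \cite{Ta}.
\item[(F3)] Finitely many vectors of $\R^k$ of Euclidean norm at most $1$ can be given signs so that their sum has sup norm at most $C\sqrt{\log(k+1)}$ \cite{Ba}.
\item[(F4)] Among open sets $O\subset\R^d$ of given volume, balls minimize the principal Dirichlet eigenvalue $\lambda(O)$. If $|O_k|\to|\rho\BB|$ and $\lambda(O_k)\to\lambda(\rho\BB)$, then $|O_k\triangle(z_k+\rho\BB)|\to0$ for some points $z_k$ \cite{FMP}.
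\end{itemize}

Section~\ref{sec:conf} contains the estimates on walks confined to a ball. The theorems are proved in Section~\ref{sec:proof}.

\section{Confined random walks}\label{sec:conf}

From now on $\Lambda:=\lceil\log n\rceil^3$. By an \emph{interval} of monomers we mean a set $(a,b]\subset(0,n]$ with $a$ and $b$ even.

\subsection{Screening}

Let $D\subset\Z^d$ be finite and connected, with $|D|\ge2$. Let $f$ be positive on $D$ and zero elsewhere, with $f(y)\le2f(x)$ for neighbours $x,y\in D$. For such neighbours put
\[
p(x,y):=\frac{f(y)}{2d\,\Pi f(x)}\ge\frac1{8d}.
\]
This kernel is reversible for the probability measure $\mu\propto f\,\Pi f$. Let $\mu^0,\mu^1$ be $\mu$ conditioned on even and odd sites. For a path $s_0,\dots,s_m$ in $D$,
\begin{equation}\label{eq:RN}
\frac{(2d)^{-m}}{\prod_{i=1}^mp(s_{i-1},s_i)}=\frac{f(s_0)}{f(s_m)}\prod_{i=0}^{m-1}\frac{\Pi f}{f}(s_i).
\end{equation}

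A \emph{strand} is a path $S_0,\dots,S_m$ from an even site, carrying $m$ consecutive charges, which we relabel $\omega_1,\dots,\omega_m$. Consider one or several strands, with total charge profile $Q$. Under $\tP$ they are independent Markov chains with kernel $p$, and the charges are frozen.

A \emph{hairpin} is an index $i\equiv1\pmod 3$ of a strand, with $i<m$, such that $\omega_i=1$ and $S_{i-1}=S_{i+1}$. Its base is $S_{i-1}$ and its tip is $S_i$. Let $h(x)$ be the number of hairpins with base $x$. Let $\G$ be the $\sigma$-algebra generated by the charges and by all positions other than tips, and put $\bar Q:=\tE[Q\,|\,\G]$. Given $\G$ the tips are independent, and a tip with base $x$ has law
\[
\kappa(x,y)\propto p(x,y)p(y,x),\qquad \kappa(x,y)\ge\kappa_0:=(8d)^{-2}.
\]
A \emph{transfer} is a real function $J$ on ordered pairs of neighbours in $D$ such that $\sum_yJ(x,y)=0$ for all $x$. We write $\partial J(y):=\sum_xJ(x,y)$.

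\begin{lem}\label{lem:screen}
Let the strands have total length $m$, and let $J$ be a $\G$-measurable transfer. On the event that $|J(x,y)|+1\le\kappa_0h(x)/2$ for all $(x,y)$,
\[
-\log\tP\big(\|Q-\bar Q-\partial J\|_\infty\le2d\,\big|\,\G\big)\le\frac{|D|}2\log\frac m{|D|}+C|D|+C\sum_{(x,y)}\frac{J(x,y)^2}{h(x)} .
\]
\end{lem}

The use of permanents below is in substance the capacity inequality of Gurvits \cite{Gu}.

\begin{proof}
Choose integers $k(x,y)$ within distance $1$ of $h(x)\kappa(x,y)+J(x,y)$, with $\sum_yk(x,y)=h(x)$. They are positive. Put $k(y):=\sum_xk(x,y)$. It suffices to bound from below the probability of the event $A$ that each $y$ receives exactly $k(y)$ tips.

Among the stochastic kernels $q$ on neighbouring pairs that satisfy $\sum_xh(x)q(x,y)=k(y)$ for all $y$, minimize
\[
I(q):=\sum_{(x,y)}h(x)q(x,y)\log\frac{q(x,y)}{\kappa(x,y)} .
\]
The positive kernel $k(x,y)/h(x)$ is admissible. Bounding relative entropy by chi-square distance gives $\min I\le C\sum(J^2+1)/h$. The minimizer $q$ is positive, because $t\log t$ has infinite slope at $0$. By Lagrange multipliers, $q(x,y)=\kappa(x,y)a(x)b(y)$. On $A$, the likelihood ratio of $q$ to $\kappa$ is therefore the constant $\prod_xa(x)^{h(x)}\prod_yb(y)^{k(y)}=e^{I(q)}$.

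Let $q(A)$ be the probability of $A$ when the tips are drawn from $q$. Form the matrix with one row for each hairpin, $k(y)$ columns for each $y$, and entries $q(x,y)/k(y)$. It is doubly stochastic, and its permanent equals $q(A)\prod_yk(y)!\,k(y)^{-k(y)}$. By (F1) the permanent is at least $e^{-\sum_yk(y)}$. Since $k!\le e\,k^{k+1/2}e^{-k}$ and $\sum_yk(y)\le m$,
\[
q(A)\ge\prod_y\big(e\sqrt{k(y)}\big)^{-1}\ge e^{-|D|}(m/|D|)^{-|D|/2}.\qedhere
\]
\end{proof}

Bounds pass to conditional expectations by the inequalities of Jensen and Markov. If $\|\cdot\|$ is a seminorm, $A\in\G$ and $\|X\|\le n^2$ on $A$, then for $b\ge0$
\begin{equation}\label{eq:jensen}
\tP\big(A,\ \|\tE[X\,|\,\G]\|>b+1\big)\le n^2\,\tP\big(A,\ \|X\|>b\big).
\end{equation}

Below we attach a pair $(D,f)$ to each integer radius $r$. For a family of disjoint intervals, let $\Omega^0$ and $\Omega^1$ be the sums of its charges with even and odd index. If the corresponding strands start from $\mu^0$, then $\tE Q=\Omega^0\mu^0+\Omega^1\mu^1$. We say that the family \emph{can be packed with radius $r$ at cost $t$} if, for some even starting points, independent simple random walks carrying these intervals stay in $D$ and satisfy
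\begin{equation}\label{eq:pack}
\|Q-\Omega^0\mu^0-\Omega^1\mu^1\|_\infty\le2d
\end{equation}
with probability at least $e^{-t}$.

\subsection{One strand in dimension $d\ge2$}

Take $D:=\{x:|x|\le r-r^{1/3}\}$ and $f(x):=\varphi(x/r)$ on $D$, and consider one strand of length $m$, where
\begin{equation}\label{eq:range}
r\ge\Lambda^{30},\qquad r^{d+3/2}\le m\le n.
\end{equation}
Since $\varphi(z)\asymp1-|z|$, we have $\mu\asymp r^{-d}f^2$, and $w(x):=m\mu(x)\ge cr^{1/6}$. The set $\partial D$ of sites of $D$ with a neighbour outside $D$ satisfies $\mu(\partial D)\le Cr^{-7/3}$. We have $\Pi f/f\ge c$ on $D$ and, by Taylor's formula,
\begin{equation}\label{eq:taylor}
\Pi f/f=1-\lambda r^{-2}+O(r^{-10/3})\quad\text{on }D\setminus\partial D .
\end{equation}
Let $N^\circ(x)$ count the visits to $x$ at times $i\not\equiv1\pmod3$; it is $\G$-measurable. If $N^\circ\le4w$ on $D$, then every $x$ is visited at most $Cw(x)$ times in all. Consequently,
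\begin{equation}\label{eq:kin}
N^\circ\le4w\quad\Longrightarrow\quad\text{the ratio \eqref{eq:RN} is at least }e^{-(\lambda+o(1))m/r^2}.
\end{equation}

Let $\nu^0,\nu^1$ be uniform on the even and odd sites of $\{|z|\le r/4\}$, and let $\nu_x$ be the one with the parity of $x$. Join $x\in D$ to a site $z$ with law $\nu_x$ by a coordinatewise monotone lattice path in $D$, obtained by rounding the coordinates of the segment $[x,z]$ towards zero. Let $q_x(u)$ be the probability that this path visits $u$. A visit forces $z$ into a cone with apex $x$ and aperture $C/|u-x|$, and implies $|u|\le\max(|x|,r/4)$. Hence
\begin{equation}\label{eq:q}
q_x(u)\le C(1+|u-x|)^{1-d},\qquad w(x)\le Cw(u)\ \text{ if }q_x(u)>0 .
\end{equation}
Note that $\gamma:=\sum_{|u|\le2r}(1+|u|)^{2-2d}$ is bounded for $d\ge3$ and at most $C\log r$ for $d=2$.

Write the path as $y_0,u_1,y_1,\dots,u_k,y_k$, and let $\theta_x$ be the expectation of the transfer $\sum_j(\ind{(u_j,y_j)}-\ind{(u_j,y_{j-1})})$. Then $\partial\theta_x=\nu_x-\delta_x$ and $|\theta_x(u,y)|\le q_x(u)$. Set
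\[
X:=\sum_{i=1}^m\omega_i\theta_{S_i},\qquad J:=\tE[X\,|\,\G],\qquad\|J\|_w^2:=\sum_{(u,y)}\frac{J(u,y)^2}{w(u)} .
\]
With this choice,
\begin{equation}\label{eq:target}
\bar Q+\partial J=\Omega^0\nu^0+\Omega^1\nu^1,\qquad\bar Q+\partial(J-\tE J)=\tE Q .
\end{equation}

\begin{lem}\label{lem:typ}
Assume \eqref{eq:range}. For any initial law, the following hold with $\PP\otimes\tP$-probability at least $1-n^{-20}$:
\begin{align*}
(i)&\quad h\ge c_1w\ \text{ and }\ N^\circ\le3w\ \text{ on }D;\\
(ii)&\quad |J(u,y)|\le\Lambda\sqrt{w(u)}\ \text{ for all }(u,y);\\
(iii)&\quad\|J\|_w^2\le C(r^d+r^2\log n).
\end{align*}
\end{lem}

\begin{proof}
The random paths give a unit flow of energy at most $C\gamma/\min\mu$, for the conductances $\mu(x)p(x,y)$, between any two sites of equal parity. One more edge handles opposite parities. By the commute time identity, all mean hitting and return times are at most $t_*:=C\gamma/\min\mu\le m/\Lambda$.

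Let $\tau$ be the first positive time at $x$. From $\tau^k\le k\sum_{i<\tau}(\tau-i)^{k-1}$ and the Markov property we get $\tE_y\tau^k\le k!\,t_*^{k-1}\tE_y\tau$. Also $\tE_x\tau=1/\mu(x)$. By Bernstein's inequality, with probability $1-Ce^{-c\Lambda}$ the number of visits to $x$ lies between $w(x)/3$ and $3w(x)$. Group the excursions from $x$ in triples. With probability at least $\kappa_0^3$, the three excursions of a triple have length $2$. One of them is then centred at a time $i\equiv1\pmod 3$, and it is a hairpin if $\omega_i=1$. Binomial tail bounds give (i).

Now fix a path with $N^\circ\le3w$. By \eqref{eq:q}, $X(u,y)$ is a Rademacher sum of variance at most $C\gamma w(u)$. Hoeffding's inequality and \eqref{eq:jensen} give (ii). Moreover $\EE\|X\|_w^2\le C\gamma r^d$. For $a\in\R^m$ put $b(x)^2:=\sum_{i:S_i=x}a_i^2$. By the Cauchy--Schwarz inequality and \eqref{eq:q},
\[
w(u)^{-1/2}\Big|\sum_ia_i\theta_{S_i}(u,y)\Big|\le C\sum_{x\in D}(1+|u-x|)^{1-d}\,b(x).
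\]
By Young's inequality, $\|X\|_w$ is a convex $Cr$-Lipschitz function of the charges. Then (F2) with $t=C\sqrt{\log n}$, followed by \eqref{eq:jensen}, gives (iii).
\end{proof}

For $r=r_n:=\lfloor\rho\alpha_n\rfloor$ we have
\begin{equation}\label{eq:chi}
\frac{\lambda n}{r^2}+\frac{|D|}2\log\frac n{|D|}+C|D|=(\chi+o(1))e_n .
\end{equation}

\begin{pr}\label{pr:one}
Let $d\ge2$. With $\PP$-probability at least $1-n^{-2}$,
\[
-\log P\Big(\max_{i\le n}|S_i|\le r_n,\ H_n\le Cr_n^d+C\Omega_n^2r_n^{-d}\Big)\le(\chi+o(1))e_n+Cr_n^2\log n ,
\]
where the term $o(1)$ is deterministic.
\end{pr}

\begin{proof}
Take $m=n$ and $S_0=0$. By Markov's inequality, with $\PP$-probability at least $1-n^{-2}$ the event of Lemma~\ref{lem:typ}, which belongs to $\G$, has $\tP$-probability at least $1/2$. Apply Lemma~\ref{lem:screen} on this event. The first identity in \eqref{eq:target} bounds $H_n$, and \eqref{eq:kin} and \eqref{eq:chi} bound the probability.
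\end{proof}

\subsection{Packing in the plane}

Let $d=2$. The term $r_n^2\log n$ is now of order $e_n$, and we must remove it. In this subsection all strands start from $\mu^0$, and $I_n$ is a deterministic interval of length $m\ge n/2$. The rounding argument below goes back to B\'ar\'any and Grinberg \cite{BG}.

\begin{lem}\label{lem:low}
Consider the strand carrying $I_n$, with $r=r_n$, and fix an integer $L\ge2$. For $\PP$-a.e.\ $\omega$, with $\tP$-probability at least $e^{-o(e_n)}$,
\begin{equation}\label{eq:low}
h\ge\frac{c_1w}2,\quad N^\circ\le4w,\quad|J-\tE J|\le2\Lambda^2\sqrt w,\quad\|J-\tE J\|_w^2\le\frac{Ce_n}L .
\end{equation}
\end{lem}

\begin{proof}
Cut the strand into $K\asymp r^2\sqrt{\log n}$ blocks with lengths between $T:=r^2\sqrt{\log n}$ and $3T$, all but the last divisible by $6$. Let $Y$ be the sequence of positions at the ends of the blocks. Let $X_j$ and $J_j$ be the contributions of block $j$ to $X$ and $J$, and put $W_j:=\tE[X_j|Y]=\tE[J_j|Y]$.

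\emph{Step 1: second moments.} We claim that, $\PP$-a.s.,
\begin{gather}
\sum_j\tE\|X_j\|_w^2\le Ce_n,\qquad\sum_j\tE\|W_j\|_w^2=o(e_n),\label{eq:AC}\\
\lim_{s\to\infty}\limsup_{n\to\infty}\ e_n^{-1}\sum_j\tE\big(\|X_j\|_w^2-se_n/K\big)_+=0.\label{eq:UI}
\end{gather}
We first prove this for the $\PP$-means. By \eqref{eq:q}, $\|\theta_x\|_w^2\le C\gamma/w(x)$. The times spent in a set $A$ therefore contribute at most $C\gamma|A|/K$ to $\EE\tE\|X_j\|_w^2$. Taking $A=D$ gives the first bound. The layer $\{|x|>(1-\varepsilon)r\}$ contributes at most $C\varepsilon e_n/K$. For $x,x'$ outside this layer, \eqref{eq:q} gives
\begin{equation}\label{eq:inner}
|\langle\theta_x,\theta_{x'}\rangle_w|\le C_\varepsilon\frac{r^2}m\log\frac{4r}{1+|x-x'|}.
\end{equation}
By Khintchine's inequality, the part of $X_j$ coming from outside the layer has fourth moment at most $C_\varepsilon(e_n/K)^2$. This yields \eqref{eq:UI} in mean.

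Let $S'$ be a copy of $S$, conditionally independent given $Y$. By \eqref{eq:inner},
\[
\sum_j\EE\tE\|W_j\|_w^2\le C\varepsilon e_n+C_\varepsilon\frac{r^2}m\sum_{i\le m}\tE\log\frac{4r}{1+|S_i-S_i'|}.
\]
Fix $\eta\in(0,1)$ and put $t:=\lfloor r^{2-\eta}\rfloor$. It is enough to show that $\tP(|S_i-S'_i|\le r^{1-\eta})\to0$ uniformly in those $i$ that are farther than $t$ from the ends of the blocks. By the Markov property, this probability is at most $\tP(|S_i-g(S_{i-t},S_{i+t})|\le r^{1-\eta})$ for some function $g$. The path between times $i-t$ and $i+t$ meets $\partial D$ with probability at most $Ctr^{-7/3}\to0$. By \eqref{eq:RN} and \eqref{eq:taylor}, each such path that avoids $\partial D$ has probability at most $Cr^{-2}4^{-2t}$. We are thus reduced to simple random walk, for which, whatever $g$ and $M\ge1$,
\[
P\big(|S_t-g(S_{2t})|\le r^{1-\eta}\big)\le P\big(|S_{2t}|>M\sqrt t\big)+CM^2t\,r^{2-2\eta}\,t^{-2}\le\frac2{M^2}+\frac{CM^2}{r^{\eta}}.
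\]
This proves the claims in mean. In each of the three sums, the terms are independent under $\PP$ and bounded by $\tE\|X_j\|_w^2$. The latter is a nonnegative quadratic form in the charges, so its $L^k(\PP)$-norm is at most $C_ke_n/K$. Each sum is therefore within $C_ke_nK^{-1/2}$ of its mean in $L^k(\PP)$. Since $K\ge n^{1/3}$, the Borel--Cantelli lemma completes the step.

\emph{Step 2: spectral gap.} For a function $g$ on $D$, let $|\nabla g|(u)$ be its largest absolute increment along an edge of $D$ at $u$. Then $|g(x)-\nu_x(g)|\le\sum_uq_x(u)|\nabla g|(u)$. By \eqref{eq:q} and Young's inequality,
\[
\sum_x\mu(x)|g(x)-\nu_x(g)|^2\le Cr^2\sum_u\mu(u)|\nabla g|(u)^2 .
\]
The spectrum of $p$ is symmetric, and eigenfunctions with eigenvalue other than $\pm1$ have mean zero on each parity class. These eigenvalues thus have modulus at most $1-cr^{-2}$. Since $W_j$ depends only on the two ends of its block and $T\ge r^2$, the correlations of the $W_j$ decay geometrically, and
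\begin{equation}\label{eq:W}
\tE\Big\|\sum_jW_j-\tE J\Big\|_w^2\le C\sum_j\tE\|W_j\|_w^2=o(e_n).
\end{equation}

\emph{Step 3: selection.} Call a path \emph{typical} if it satisfies Lemma~\ref{lem:typ}(i)--(ii), if each block visits each $x$ at most $Cw(x)r^{-1/2}$ times, and if $\sum_jJ_j(u,y)^2\le\Lambda^2w(u)$ for all $(u,y)$. This fails with $\PP\otimes\tP$-probability at most $n^{-10}$. For the second condition, apply Lemma~\ref{lem:typ}(i) with $\lceil mr^{-1/2}\rceil$ in place of $m$. For the third, apply Hoeffding's inequality to each $X_j(u,y)$, add the variances, and use \eqref{eq:jensen}. Hence, $\PP$-a.s., a path is typical with $\tP$-probability at least $1-n^{-5}$.

Sample $Y$ and then, given $Y$, sample $L$ independent copies of each block, indexed by $a\le L$. For fixed $a$ these copies form a path of law $\tP$. By \eqref{eq:AC}, \eqref{eq:UI}, \eqref{eq:W} and Jensen's inequality, there is an $s$ such that, with probability at least $1/2$, these $L$ paths are typical and
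\[
\Big\|\frac1L\sum_{j,a}J_j(a)-\tE J\Big\|_w^2\le\frac{Ce_n}L,\qquad\sum_{j,a}\Big(\|J_j(a)\|_w^2-\frac{se_n}K\Big)_+\le\frac{e_n}L .
\]
Fix such a sample. Consider the families of probability vectors $(\ell_j(a))_{a\le L}$, $j\le K$, for which the weighted sums of the block contributions to $J$, $h$ and $N^\circ$ are the same as for $\ell_j(a)\equiv1/L$. They form a polytope defined by nonnegativity and at most $K+Cr^2$ equations. At a vertex, all but $Cr^2=o(K)$ of the $\ell_j$ are point masses. Take such a vertex and choose $a_j$ independently with law $\ell_j$.

The mean square deviation of the resulting $J$ from its mean, in the norm $\|\cdot\|_w$, is at most $Cr^2se_n/K+e_n/L\le2e_n/L$. By Bernstein's inequality for $h$ and $N^\circ$, and Hoeffding's for $J$, the first three bounds in \eqref{eq:low} hold with probability tending to one. Thus some choice $(a_j)$ satisfies \eqref{eq:low}. Finally, before the sample is fixed, each of the $L^K$ choices produces a path of law $\tP$. Therefore \eqref{eq:low} has probability at least $L^{-K}/2=e^{-o(e_n)}$.
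\end{proof}

\begin{pr}\label{pr:plane}
Let $d=2$. For $\PP$-a.e.\ $\omega$ and large $n$, the following holds for every $r\ge\Lambda^{30}$ and every family of disjoint intervals, each of length at least $r^{7/2}$.

\emph{(i)} The family can be packed with radius $r$ at cost $Cm/r^2+\Lambda^5r^2$, where $m$ is its total length.

\emph{(ii)} If $r=r_n$, one interval is $I_n$, and the others have total length at most $n/\Lambda^{10}$, then it can be packed at cost $(\chi+o(1))e_n$.
\end{pr}

\begin{proof}
There are at most $n^3$ choices of an interval and a radius. By Markov's inequality and the Borel--Cantelli lemma, we may assume that for all of them the event of Lemma~\ref{lem:typ} has $\tP$-probability at least $1-n^{-10}$.

Let $J$ and $w$ now denote sums over the strands. The strands are independent, and each transfer is bounded by $n$, so truncating it at the level of Lemma~\ref{lem:typ}(ii) changes its mean by at most $n^{-9}$. By Hoeffding's inequality, with probability at least $1/2$ every strand satisfies Lemma~\ref{lem:typ}(i) and $|J-\tE J|\le\Lambda^2\sqrt w$ everywhere. Apply Lemma~\ref{lem:screen} to the transfer $J-\tE J$, use \eqref{eq:target}, and apply \eqref{eq:kin} to each strand. This proves (i) for random starting points, hence for some fixed ones.

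For (ii), treat the short intervals in the same way and use Lemma~\ref{lem:low} for $I_n$. The last sum in Lemma~\ref{lem:screen} is then at most $Ce_n/L+C\Lambda^{-6}r^2$. Use \eqref{eq:chi} and let $L\to\infty$.
\end{proof}

\subsection{Packing on the line}

Let $d=1$, $D:=\{|x|<r\}$ with $r\ge2$, and $f(x):=\cos(\pi x/2r)$. Then $\Pi f=\cos(\pi/2r)f$ on $D$, and $\mu(x)\asymp\delta(x)^2/r^3$ with $\delta(x):=r-|x|$.

We need a consequence of (F3). Let $L$ be a power of $2$, and let $v_j(a)\in\R^k$, $a\le L$, have Euclidean norm at most $1$. Then there are indices $a_j$ such that
\begin{equation}\label{eq:bal}
\Big\|\sum_j\Big(v_j(a_j)-\frac1L\sum_av_j(a)\Big)\Big\|_\infty\le C\log L\,\sqrt{\log(k+1)}.
\end{equation}
Indeed, split the candidates for each $j$ into two halves. Keeping one half changes their average by plus or minus a vector of norm at most $1$. Choose the signs by (F3), and repeat $\log_2L$ times.

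\begin{pr}\label{pr:line}
Let $d=1$. For $\PP$-a.e.\ $\omega$ and large $n$, for all $r\ge2$, every interval of length $m\ge\Lambda^{10}r^3$ can be packed with radius $r$ at cost $Cm/r^2$.
\end{pr}

\begin{proof}
Start the strand from $\mu^0$. Cut it into $K$ blocks with lengths between $\Lambda r^2$ and $3\Lambda r^2$, all but the last divisible by $6$. Let $\mathcal A$ be the family of nonempty sets formed by the even, or the odd, sites of a dyadic interval of integers contained in $D$. Put $\delta(A):=\max_{x\in A}\delta(x)$. Write $Q_j$, $\bar Q_j$, $h_j$ for the contributions of block $j$, and $Q_j(A):=\sum_{x\in A}Q_j(x)$. To block $j$ we associate the vector
\[
v_j:=\Big(\big(\bar Q_j(A)/\delta(A)\big)_{A\in\mathcal A},\ \big(h_j(x)/\delta(x)^2\big)_{x\in D}\Big).
\]

For $t\le r^2$, $p^t(x,x)$ is at most $C$ times the return probability of simple random walk killed outside $D$. So the mean number of visits to $x$ in a block is at most $C\Lambda\delta(x)$, from any starting point. By the Markov property, the number of visits exceeds $\Lambda^2\delta(x)$ with probability at most $Ce^{-c\Lambda}$. Together with Hoeffding's inequality this shows that, outside an event of $\PP\otimes\tP$-probability $e^{-c\Lambda}$, we have $h_j\le\Lambda^2\delta$ and
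\[
\sum_{A\in\mathcal A}\frac{Q_j(A)^2}{\delta(A)^2}\le\Lambda^3\sum_{A\in\mathcal A}\sum_{x\in A}\frac1{\delta(x)}\le C\Lambda^3(\log n)^2 .
\]
Use \eqref{eq:jensen}, Markov's inequality and the Borel--Cantelli lemma. We may assume that, for all intervals, radii and blocks,
\begin{equation}\label{eq:vj}
\tP\big(\|v_j\|_2>C\Lambda^2\big)\le n^{-20}.
\end{equation}
We may also assume that each residue class modulo $6$ of the interval carries at least $m/20$ positive charges, so that $\tE h(x)\ge cm\mu(x)$.

The eigenvalues of $p$ are $\cos(k\pi/2r)/\cos(\pi/2r)$, $0<k<2r$. Over one block, the transition probabilities from even sites are therefore $\mu^0(y)(1+O(n^{-100}))$. Let $P^*$ be the law under which the $K+1$ ends of the blocks are independent with law $\mu^0$ and are joined by independent $p$-bridges. Then $dP^*/d\tP=1+O(n^{-99})$.

Let $L\in[n^4,2n^4]$ be a power of $2$. Sample $L$ independent candidates for each end. For each block $j$ and each pair $(a,b)$ of candidates for its ends, sample an independent bridge, with associated vector $v_j(a,b)$. By \eqref{eq:vj}, with probability tending to one all these vectors have norm at most $C\Lambda^2$. The coordinates of $v_j$ are bounded by the length of block $j$. Hence each coordinate of $\sum_jL^{-2}\sum_{a,b}v_j(a,b)$ has standard deviation at most $n\sqrt{2/L}$, and with probability tending to one all of them are within $1$ of their means.

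On these events apply \eqref{eq:bal} twice. First choose the even-numbered ends, attaching to each candidate the vectors of the adjacent blocks averaged over their other ends. Then choose the odd-numbered ends. We obtain a path with
\begin{equation}\label{eq:sel}
\Big\|\sum_j(v_j-\tE v_j)\Big\|_\infty\le\Lambda^3 .
\end{equation}
Each of the $L^{K+1}$ choices produces a path of law $P^*$, so \eqref{eq:sel} has $\tP$-probability at least $L^{-K-1}/4$.

On the $\G$-measurable event \eqref{eq:sel} we have $h(x)\ge\Lambda^9\delta(x)^2$. The function $\tE Q-\bar Q$ has sum zero on each parity class. Therefore
\[
J(x,x+1)=-J(x,x-1):=\sum_{y>x,\ y-x\text{ odd}}(\tE Q-\bar Q)(y)
\]
defines a transfer with $\bar Q+\partial J=\tE Q$. For $x\ge0$ the sum splits over at most $C\log n$ sets $A\in\mathcal A$ with $\delta(A)\le\delta(x)$. For $x<0$ the same is true of the complementary sum over $y<x$. Hence $|J(x,y)|\le\Lambda^4\delta(x)$, and Lemma~\ref{lem:screen} gives \eqref{eq:pack} with conditional probability at least $e^{-Cr\log n}$. The ratio \eqref{eq:RN} is at least $r^{-1}e^{-Cm/r^2}$. Since $(K+r)\log n\le m/r^2$, the proof is complete.
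\end{proof}

\section{Proof of Theorems~\ref{th:size} and~\ref{th:shape}}\label{sec:proof}

We bound the partition function from below, and then bound from above the weight of the paths to be excluded.

\subsection{Lower bounds}

\begin{pr}\label{pr:lower}
For $\PP$-a.e.\ $\omega$ and large $n$, we have $-\log Z_n^\omega\le\Gamma_n(\log n)^C$ if $d=1$, and $-\log Z_n^\omega\le(\chi+o(1))e_n$ if $d\ge2$.
\end{pr}

\begin{proof}
For $d\ge3$ this follows from Proposition~\ref{pr:one}, since a.s.\ $\Omega_n^2\le n\log n$ eventually. Let $d\le2$. We construct a set of paths and bound both its \emph{cost}, that is, minus the logarithm of its probability, and its energy. One more monomer changes $\sqrt{H_n}$ by at most $1$, so we may take $n$ even.

\emph{Step 1: intervals with a prescribed charge.} For an interval $I$ put $V(I):=\frac12(\Omega^1+\Omega^0,\,\Omega^1-\Omega^0)$. Then $k\mapsto V((0,2k])$ is a simple random walk on $\Z^2$. Call $I$ \emph{good} if $d=1$, or if $d=2$ and its charges satisfy the conclusion of Proposition~\ref{pr:one} with $|I|$ in place of $n$. Almost surely, for large $n$:
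\begin{itemize}
\item[(a)] $\|V(I)\|_\infty\le|I|^{1/2}\log n$ for all intervals $I$;
\item[(b)] for all integers $s\ge\Lambda$ and all $v\in\Z^2$ with $\|v\|_\infty\le s$, every interval of length at least $\Lambda s^2$ contains a good interval $I$ with $2s^2\le|I|\le4s^2$ and $V(I)=v$.
\end{itemize}
Item (a) follows from Hoeffding's inequality. For (b), the planar walk visits $v$ between times $s^2$ and $2s^2$ with probability at least $c/\log s$; to see this, divide the mean number of visits by the truncated Green function. The probability that one of the corresponding intervals is not good is at most $s^{-2}$. An interval of length $\Lambda s^2$ allows at least $\Lambda/5$ independent attempts, which all fail with probability at most $e^{-c(\log n)^2}$. A union bound gives (b).

\emph{Step 2: a tree of intervals.} Put $B:=\Lambda^{20}$ and
\[
s_0:=\|V((0,n])\|_\infty+\lceil n^{1/3}\rceil\ \text{ if }d=1,\qquad s_0:=\lceil\sqrt n\log\log n\rceil\ \text{ if }d=2 .
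\]
By the law of the iterated logarithm, $\|V((0,n])\|_\infty\le s_0\le\sqrt{\Lambda n}$. Let $s_j:=\lceil s_0B^{-j}\rceil$, and let $j_*$ be the first $j$ with $s_j\le B^{20}$. Then $2\le j_*\le\log n$, and $B^js_j\le2s_0$ for $j\le j_*$.

The root, of generation $0$, is $(0,n']$ with $n':=2\lfloor n/(2\Lambda^{10})\rfloor$. Given a node $I$ of generation $j<j_*$, write $V(I)$ as a sum of $B$ vectors of $\Z^2$ of sup norm at most $s_{j+1}$. For the root, use $V((0,n])$ instead of $V(I)$. Cut $I$ into $2B+1$ intervals of length at least $|I|/(3B)\ge\Lambda s_{j+1}^2$. By (b), the $B$ even-numbered ones contain good intervals with the prescribed values of $V$ and with lengths in $[2s_{j+1}^2,4s_{j+1}^2]$. These are the children of $I$. What remains of $I$ consists of $B+1$ \emph{gaps}, each of length at least $|I|/(3B)$.

The \emph{core} consists of the gaps of the root and the interval $(n',n]$; it is attached to the root. The \emph{bead} attached to a node of generation $j\le j_*-2$ consists of the gaps of its children. Its total length is at most $16s_j^2/B$. The \emph{leaves} are the nodes of generation $j_*$. The core, beads and leaves partition $(0,n]$, and $V$ sums to zero over the core and over each bead.

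\emph{Step 3: the paths.} Give the root the cube of $\R^d$ of volume $s_0$ centred at $0$. Divide the cube of each node into $B$ equal cubes, one for each child; note that $B$ is a square. In generation $j$ the side length is $\ell_j:=(s_0B^{-j})^{1/d}$. Let $x_I$ be an even site closest to the centre of the cube of $I$. We require the walk to be at $x_I$ at the start of each node $I$, and also at its end unless $I$ is a leaf, and to be at $0$ at time $n$.

Consider the core or a bead, attached to a node $I$ of generation $j$. In each of its intervals, the first and the last $2\lceil10\ell_j\rceil$ monomers are \emph{links}, and the others form the \emph{middle}. Middles have length at least $n/B^2$ in the core and at least $s_j^2/(3B^3)$ in a bead. We pack them around $x_I$ with the following radii $r\le\ell_j$:
\[
\begin{array}{c|cc}
&\text{core}&\text{bead}\\\hline
d=1&\lfloor n^{1/3}/B\rfloor&\lfloor s_j^{2/3}/B^2\rfloor\\
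d=2&r_n&\lfloor s_j^{1/2}/B^{1/4}\rfloor
\end{array}
\]
For $d=1$ each middle is packed separately by Proposition~\ref{pr:line}. For $d=2$ they are packed jointly by Proposition~\ref{pr:plane}, with $I_n$ the middle of $(n',n]$, which is deterministic. The lower bounds on the lengths show that these propositions apply.

Each link follows a prescribed path from the current position to the next required one. It is long enough to do so, and it spends any spare steps going straight out and back. It thus visits each site a bounded number of times. For $d=1$, a leaf $I$ oscillates between $x_I$ and $x_I+1$. For $d=2$, it realizes the event of Proposition~\ref{pr:one}, and so stays within $2\ell_{j_*}$ of $x_I$. By the Markov property, the costs of all these requirements add up.

\emph{Step 4: cost and energy.} In the core or a bead, the sums $\Omega^0,\Omega^1$ of the middles are the opposites of those of the links. By (a) and \eqref{eq:pack}, its charge profile has $\ell^2$-norm at most
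\[
Cr^{d/2}+CB^2\ell_j^{1/2}\log n .
\]
Its links cost at most $CB^2\ell_j$. The profile is supported within $C\ell_j$ of $x_I$, so the profiles of one generation have bounded overlap. The same is true of the leaves.

For $d=1$, the cost and the energy of the core, a bead or a leaf of generation $j$ are at most $B^{61}s_j$. We sum over the $B^j$ nodes of a generation, and use the triangle inequality in $\ell^2$ across generations. The total cost and $H_n$ are then at most $B^{62}s_0\le\Gamma_n(\log n)^C$.

For $d=2$, the core has cost $(\chi+o(1))e_n$ and energy $o(e_n)$. A bead of generation $j$ has cost and energy at most $s_j/\Lambda^4$. A leaf has cost and energy at most $Cs_{j_*}\sqrt{\log s_{j_*}}\le Cs_{j_*}\sqrt{\log\log n}$. Summing in the same way, beads and leaves together have cost and energy at most $Cs_0\sqrt{\log\log n}$. This is $o(e_n)$, because $e_n=\sqrt{n\log n}$.
\end{proof}

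\subsection{The range}

For $k\ge1$ we have $\EE\,e^{-\beta(\omega_1+\dots+\omega_k)^2}\le\min(e^{-c_0},Ck^{-1/2})$ with $c_0>0$. Hence, for a fixed path,
\begin{equation}\label{eq:ann}
\EE\,e^{-\beta H_n}\le\prod_{x\in R_n}\min\big(e^{-c_0},\,CN_n(x)^{-1/2}\big).
\end{equation}
By the Borel--Cantelli lemma, the $n$-th term of a sequence of nonnegative variables is a.s.\ eventually at most $n^2$ times its mean. Applied to $E[e^{c_0|R_n|-\beta H_n}]$, this gives, a.s.\ for large $n$ and all $k$,
\begin{equation}\label{eq:large}
Z_n^\omega(|R_n|\ge k)\le n^2e^{-c_0k}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:size}]
By the Cauchy--Schwarz inequality, $H_n\ge\Omega_n^2/|R_n|$. There are at most $e^{Ck}$ connected sets of at most $k+1$ sites containing $0$. By the discrete Faber--Krahn inequality, the restriction of $\Pi$ to any of them has norm at most $1-ck^{-2/d}$. Thus, for $k\ge1$,
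\[
Z_n^\omega(|R_n|\le k)\le\min\big(e^{-\beta\Omega_n^2/k},\ e^{Ck-cnk^{-2/d}}\big).
\]
Use the first bound if $\Omega_n\ge n^{d/(d+2)}$ and the second otherwise. For $1\le k\le\Gamma_n/\log n$ we get
\begin{equation}\label{eq:small}
Z_n^\omega(|R_n|\le k)\le\exp\big(-c\,\Gamma_n(\Gamma_n/k)^{1/d}\big).
\end{equation}
Taking $k=\Gamma_n/\log n$ in \eqref{eq:large} and \eqref{eq:small} gives $-\log Z_n^\omega\ge c\Gamma_n/\log n$. Proposition~\ref{pr:lower} gives the opposite bound, since $e_n\le\Gamma_n\log n$. Finally, take $k=\Gamma_n(\log n)^{C'}$ in \eqref{eq:large} and $k=\Gamma_n(\log n)^{-C'}$ in \eqref{eq:small}, with $C'$ large, and divide by $Z_n^\omega$.
\end{proof}

\subsection{The shape}

Let $d\ge2$ and write $\alpha=\alpha_n$. For finite $F\subset\Z^d$ put $\widetilde F:=\alpha^{-1}(F+[0,1)^d)$, and let $z(F)$ minimize $|\widetilde F\triangle(z+\rho\BB)|$. For a function $\psi$ on $\R^d$ put $\psi_F(x):=\psi(x/\alpha-z(F))$. Below, $g$ ranges over the finitely supported nonnegative functions on $\Z^d$ with $\sum g^2=1$. Set $\mathcal E(g):=\langle g,(1-\Pi)g\rangle$ and
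\[
\Phi_K(g,F):=\alpha^2\mathcal E(g)+\frac{|\widetilde F|}{d+2}+K\sum_{x\notin F}g(x)^2 .
\]

\begin{lem}\label{lem:stab}
Suppose that $n\to\infty$, $K\to\infty$ and $\limsup\Phi_K(g,F)\le\chi$ along a sequence of quadruples $(n,K,g,F)$. Then $\Phi_K(g,F)\to\chi$, and $\langle g^2,\psi_F\rangle\to\int\psi\varphi_\rho^2$ for every bounded Lipschitz $\psi$.
\end{lem}

\begin{proof}
Extend $g$ multilinearly and put $\tilde g:=\alpha^{d/2}g(\alpha\,\cdot)$. Then $\frac1{2d}\int|\nabla\tilde g|^2\le\alpha^2\mathcal E(g)$, and $\tilde g$ is within $C/\alpha$ in $L^2$ of its piecewise constant analogue. So $\int\tilde g^2\to1$ and $\int_{\widetilde F^c}\tilde g^2\to0$. Let $\eta\to0$ so slowly that $O:=\{\tilde g>\eta\}$ satisfies $|O\setminus\widetilde F|\to0$. The test function $(\tilde g-\eta)_+$ is within $o(1)$ of $\tilde g$ in $L^2$. By (F4),
\[
\chi\le\lambda(O)+\frac{|O|}{d+2}\le\alpha^2\mathcal E(g)+\frac{|\widetilde F|}{d+2}+o(1)\le\chi+o(1).
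\]
This proves the first claim. It also forces $|O\triangle\widetilde F|\to0$ and $|O|\to|\rho\BB|$, and both $\lambda(O)$ and $\alpha^2\mathcal E(g)$ tend to $\lambda(\rho\BB)$. By (F4) again, $|\widetilde F\triangle(z(F)+\rho\BB)|\to0$.

The functions $\tilde g(\cdot+z(F))$ are bounded in $H^1$, hence in $L^q$ for some $q>2$. Their $L^2$-mass outside $\rho\BB$ therefore tends to zero, and by Rellich's theorem they are relatively compact in $L^2$. Any limit is nonnegative, has norm one, vanishes outside $\rho\BB$ and has energy at most $\lambda(\rho\BB)$. It is thus $\varphi_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:shape}]
Let $F_n:=\{x:N_n(x)\ge\alpha^2/\log n\}$ and $z_n:=z(F_n)$. Each site of $F_n$ contributes a factor at most $n^{-(1-o(1))/(d+2)}$ to \eqref{eq:ann}. Up to an annealed weight $e^{-2\chi e_n}$, we may thus restrict ourselves to paths with $|R_n|\le Ce_n$ and $|F_n|\le C\alpha^d$. They spend time at most $Cn/\log n$ outside $F_n$.

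List $F_n$ in the order of a tour of a spanning tree of $R_n\cup\{0\}$. The successive displacements have total $\ell^1$-length at most $Ce_n$. The number of possible sets $F_n$ is therefore at most
\[
\sum_{k\le C\alpha^d}e^{Ce_n/\log n}\Big(\sum_{x\in\Z^d}e^{-\|x\|_1/\log n}\Big)^k=e^{o(e_n)}.
\]

For bounded $U$ we have $\langle g,\Pi g\rangle\le e^{-\mathcal E(g)}$ and $\langle g,e^{-U}g\rangle\ge e^{-\langle g^2,U\rangle}$. These inequalities bound the norm of $e^{U/2}\Pi e^{U/2}$, and give
\begin{equation}\label{eq:spec}
E\,e^{\sum_{i=1}^nU(S_i)}\le Cn^{d/2}e^{\|U\|_\infty}\exp\Big(n\sup_g\big[\langle g^2,U\rangle-\mathcal E(g)\big]\Big).
\end{equation}
Let $\psi$ be Lipschitz, with $|\psi|\le1$ and $\int\psi\varphi_\rho^2=0$. For $\varepsilon\in(0,1)$ put $A_n:=\{\sum_{i=1}^n\psi_{F_n}(S_i)\ge\varepsilon n\}$. Fix $t\ge0$ and $K$. Sum over the values $F$ of $F_n$, and use the exponential Markov inequality and \eqref{eq:spec} with $U=\alpha^{-2}(t\psi_F-K\ind{F^c})$. This yields
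\begin{equation}\label{eq:ub}
\EE Z_n^\omega(A_n)\le e^{-2\chi e_n}+\exp\Big(-e_n\inf_{g,F}\big[\Phi_K(g,F)-t\langle g^2,\psi_F\rangle+t\varepsilon\big]+o(e_n)\Big).
\end{equation}
For $t=0$ the same bound holds for $\EE Z_n^\omega$. By Lemma~\ref{lem:stab}, $\inf\Phi_K\ge\chi-o(1)$ as $K,n\to\infty$. Hence a.s.\ $Z_n^\omega\le e^{-(\chi-o(1))e_n}$, and Proposition~\ref{pr:lower} completes the proof of \eqref{eq:free}.

By Lemma~\ref{lem:stab} there is also a $t>0$ such that, for large $K$ and $n$, the inequality $\Phi_K(g,F)\le\chi+2t$ implies $\langle g^2,\psi_F\rangle\le\varepsilon/2$. Take $K$ so large that, in addition, $\inf\Phi_K\ge\chi-t\varepsilon/4$ for large $n$. The infimum in \eqref{eq:ub} is then at least $\chi+t\varepsilon/4$. Comparing with \eqref{eq:free}, we get $P_n^\omega(A_n)\to0$ for $\PP$-a.e.\ $\omega$. It remains to apply this to $\pm\psi$, for a countable convergence-determining family of functions $\psi$ and all rational $\varepsilon$.
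\end{proof}

\end{document}
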